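\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\hg}{\widehat{\gamma}}
\newcommand{\tI}{\widetilde{I}}

\title[Ext and the local lifting property]{A $C^*$-algebra without the local lifting property\\ for which Ext is a group}
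\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a unital $C^*$-subalgebra $A$ of $C^*(\F_2)$ which fails the local lifting property although $\Ext(A)$ is a group. This answers negatively the question, left open by Kirchberg's work of 1993, whether these two conditions are equivalent for separable $C^*$-algebras. In fact $\Ext(A,C)$ is a group for every separable commutative $C$. We also obtain a simple quasidiagonal example, and a simple purely infinite one with $\Ext=0$.
\end{abstract}

\maketitle

A morphism between $C^*$-algebras is a $\ast$-homomorphism, and ideals are closed and two-sided. We write $\odot$, $\otimes$ and $\omax$ for the algebraic, minimal and maximal tensor products. We put $\BB=\BB(\ell^2)$ and let $\KK$ be the ideal of compact operators in $\BB$. The free group on $n$ generators is $\F_n$, and $C^*(\F_n)$ is its full $C^*$-algebra.

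A unital $C^*$-algebra $A$ has the \emph{local lifting property} (LLP) if every unital completely positive (ucp) map from $A$ into a quotient $B/J$ of a unital $C^*$-algebra has a ucp lifting on each finite dimensional operator system in $A$. For separable $A$ and $C$, let $\Ext(A,C)$ be Kasparov's semigroup of extensions of $A$ by $C\otimes\KK$. It is a group exactly when every morphism from $A$ into the corona algebra of $C\otimes\KK$ has a completely positive contractive lifting (\cite{Arv}; \cite{Bla}, 15.7). We write $\Ext(A)=\Ext(A,\C)$. If $A$ is unital, then $\Ext(A)$ is a group if and only if every unital morphism $A\to\BB/\KK$ has a ucp lifting. The same criterion holds for the original semigroup of Brown, Douglas and Fillmore (\cite{BDF}).

By the Choi--Effros theorem (\cite{CE}), $\Ext(A)$ is a group when $A$ is separable and nuclear. Anderson (\cite{And}) found the first algebra for which it is not. Later examples include those of Wassermann (\cite{Was}) and, by a theorem of Haagerup and Thorbj{\o}rnsen (\cite{HT}), the reduced $C^*$-algebra of $\F_2$. Kirchberg related the invertibility of extensions to the LLP.

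\begin{thmA}[\cite{Kir1}, \cite{Kir2}]
For a separable unital $C^*$-algebra $A$ the following are equivalent:
\begin{itemize}
\item[(i)] $A$ has the {\rm LLP};
\item[(ii)] $A\omax\BB=A\otimes\BB$;
\item[(iii)] $\Ext(C_0(\R)\otimes A)$ is a group.
\end{itemize}
These conditions imply that $\Ext(A)$ is a group. They hold for $A=C^*(\F_n)$, $n\leqslant\infty$.
\end{thmA}

Short proofs of the equivalence of (i) and (ii), and of the stability of these conditions under full free products, are given in Boca's note \cite{Bo2}. They rest on the methods of Effros and Haagerup, which also give a criterion for lifting a single morphism. If $B$ is unital and $\tau:A\to B/J$ is a unital morphism, define a $\ast$-homomorphism
\[
\sigma_\tau:A\odot\BB\to (B\otimes\BB)/(J\otimes\BB),\qquad
\sigma_\tau(a\otimes b)=\widetilde a\otimes b+J\otimes\BB,
\]
where $\widetilde a\in B$ is any lifting of $\tau(a)$.

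\begin{thmB}[\cite{EH}, Theorems 3.2 and 3.4]
Let $A$ be separable and let $J$ be separable and nuclear. Then $\tau$ has a ucp lifting if and only if $\sigma_\tau$ is contractive for the minimal norm.
\end{thmB}

To obtain this form, apply \cite{EH} to the pull-back extension of $A$ by $J$. That extension induces on $A\odot\BB$ the norm $\max\{\|\sigma_\tau(x)\|,\|x\|_{\min}\}$.

Theorem A leaves open whether the suspension can be removed from (iii): \emph{if $\Ext(A)$ is a group, must $A$ have the LLP?} The question is recorded in Ozawa's survey (\cite{Oza}, Section 3) and was taken up by Enders and Shulman, who proved the following.

\begin{thmC}[\cite{ES}]
Let $A$ be an inductive limit, with surjective connecting maps, of separable residually finite dimensional $C^*$-algebras with the lifting property. Then $\Ext(A)$ is a group if and only if $A$ has the {\rm LLP}.
\end{thmC}

This covers all separable contractible algebras and suspensions. It also covers $C^*(\F_2\times\F_2)$, which Ioana (\cite{Ioa}) and Roydor (\cite{Roy}) have recently shown to fail the LLP.

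We prove that the answer in general is negative. A $C^*$-algebra $J$ is said to have \emph{bounded trace} if the elements $h\geqslant0$ with $\sup_\rho\Tr\rho(h)<\infty$ are dense in $J_+$, where $\rho$ runs over the irreducible representations of $J$. Such algebras are liminal, hence nuclear. Examples are $\KK$, the algebras $C_0(X)\otimes\KK$, and $c_0$-direct sums of matrix algebras.

\begin{thmD}
There is a unital $C^*$-subalgebra $A$ of $C^*(\F_2)$ with the following properties.
\begin{itemize}
\item[(i)] $A$ does not have the {\rm LLP}.
\item[(ii)] If $J$ is a separable ideal with bounded trace in a $C^*$-algebra $B$, then every morphism $A\to B/J$ has a completely positive contractive lifting.
\end{itemize}
In particular $\Ext(A)$ is a group, and so is $\Ext(A,C)$ for every separable commutative $C^*$-algebra $C$.
\end{thmD}

By Choi's theorem (\cite{Cho}), this algebra is residually finite dimensional, hence quasidiagonal. Simplicity does not restore the implication either.

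\begin{thmE}
There is a separable unital simple quasidiagonal $C^*$-algebra $D$ without the {\rm LLP} such that $\Ext(D)$ is a group. The simple purely infinite algebra $D\otimes\OO_2$ also fails the {\rm LLP}, and $\Ext(D\otimes\OO_2)=0$.
\end{thmE}

The algebra $A$ contains contractions $u_1,\ldots,u_d$ such that $\|\sum u_i\otimes b_i\|_{\min}\leqslant d/10$ for all contractions $b_i\in\BB$. This inequality fails for the maximal norm. Modulo an ideal with the LLP, the tuple $u$ is in many ways a compression of its own zig-zag product $\alpha(u)$. If operators satisfy this relation approximately, then a violation of the inequality by matrices of some size leads to a violation by smaller matrices. Violations can therefore be excluded by induction. The induction uses the relation an unbounded number of times, which is why it applies to morphisms but not to ucp maps.

The zig-zag product is due to Reingold, Vadhan and Wigderson (\cite{RVW}), and the operator version used here is due to Ben-Aroya, Schwartz and Ta-Shma (\cite{BST}). Expansion was used to obstruct liftings in \cite{Was}, \cite{JP}, \cite{Ioa} and \cite{Roy}. Here it also serves to produce them.

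The first part of the paper contains the induction (Proposition \ref{key}). In the second part we construct $A$ and prove Theorem D. Theorem E is deduced in the last part.

\medskip

Put $c=1/10$. For an integer $d$, to be fixed shortly, let $z_1,\ldots,z_d$ be the canonical generators of $C^*(\F_d)$, faithfully represented in $\BB$. For a tuple $w=(w_1,\ldots,w_d)$ in a $C^*$-algebra, set
\[
\gamma(w)=\frac1d\,\bigg\|\sum_{i=1}^d w_i\otimes z_i\bigg\|_{\min}.
\]
This is a norm. It does not increase under completely contractive maps, and its value on a direct sum of tuples is the supremum of its values on the summands.

Let $S_1(\HH)$ and $S_2(\HH)$ be the trace class and the Hilbert--Schmidt class, with norms $\|\cdot\|_1$ and $\|\cdot\|_2$ taken with respect to the usual trace $\Tr$. For $w\in\BB(\HH)^d$, put
\[
\Phi_w(X)=\frac1d\sum_{i=1}^d w_iXw_i^*,
\]
and write $\|\Phi_w\|$ for the norm of this map on $S_2(\HH)$. We need some standard facts, essentially from \cite{Haa}.

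\begin{lemma}\label{gamma}
Let $w\in\BB(\HH)^d$.
\begin{itemize}
\item[(i)] $\|\sum w_i\otimes b_i\|_{\min}\leqslant d\,\gamma(w)$ for all contractions $b_i$. Consequently, if $v_i\in\BB(\HH)$ are contractions, then the maps $X\mapsto\frac1d\sum w_iXv_i^*$ and $X\mapsto\frac1d\sum v_iXw_i^*$ have norm at most $\gamma(w)$ on $S_2(\HH)$.
\item[(ii)] $\gamma(w)^2\leqslant\|\Phi_w\|$.
\item[(iii)] $\gamma(w)\leqslant c$ if and only if there are $p_i,q_i\in\BB(\HH)$ with
\[
\begin{pmatrix}p_i&w_i\\ w_i^*&q_i\end{pmatrix}\geqslant0\quad(1\leqslant i\leqslant d),\qquad
\sum_i p_i\leqslant cd,\qquad \sum_i q_i\leqslant cd .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Dilate the $b_i$ to unitaries and use the universal property of the $z_i$. Under the identification $S_2(\HH)=\HH\otimes\overline{\HH}$, the first map is $\frac1d\sum w_i\otimes\overline{v_i}$. The estimate for the second follows by taking adjoints.

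(ii) Apply Haagerup's inequality (\cite{Haa}, Lemma 2.4)
\[
\Big\|\sum w_i\otimes\overline{b_i}\Big\|^2\leqslant
\Big\|\sum w_i\otimes\overline{w_i}\Big\|\,\Big\|\sum b_i\otimes\overline{b_i}\Big\|
\]
with $b_i=\overline{z_i}$.

(iii) By (i), $d\,\gamma(w)$ is the completely bounded norm of the map $\ell^\infty_d\to\BB(\HH)$ which sends the $i$-th basis vector to $w_i$. Suppose $\gamma(w)\leqslant c$. The factorization theorem for completely bounded maps (\cite{Pau}, Theorem 8.4) gives $w_i=V^*e_iW$, where the $e_i$ are mutually orthogonal projections and $\|V\|^2,\|W\|^2\leqslant cd$. Take $p_i=V^*e_iV$ and $q_i=W^*e_iW$.

Conversely, tensor the $i$-th matrix with $1$, conjugate it by $\operatorname{diag}(1,1\otimes z_i)$, and sum over $i$. The result is a positive matrix whose diagonal entries are at most $cd$ and whose upper right entry is $\sum w_i\otimes z_i$.
\end{proof}

The next lemma is a familiar construction of quantum expanders (compare \cite{AS}).

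\begin{lemma}\label{expander}
Let $r$ be a sufficiently large power of $2$ and let $N=r^{16}$. There are unitaries $g_1,\ldots,g_r\in M_N$ such that the map $G(X)=\frac1r\sum_a g_aXg_a^*$ on $S_2(\C^N)$ satisfies $\|G-E\|\leqslant1/400$, where $E$ is the orthogonal projection onto $\C1$.
\end{lemma}

\begin{proof}
Write $N=2^n$. The $N^2$ tensor products of $n$ Pauli matrices, including the identity, form an orthogonal basis of $S_2(\C^N)$ consisting of unitaries. Each basis element $x\neq1$ commutes with half of the basis and anticommutes with the other half.

Choose $g_1,\ldots,g_r$ independently and uniformly from this basis. Then $G(1)=1$, and each $x\neq1$ is an eigenvector of $G$ whose eigenvalue is the mean of $r$ independent symmetric signs. Put $\eta=1/400$. By Hoeffding's inequality, the probability that one of these eigenvalues exceeds $\eta$ in modulus is at most $2r^{32}\exp(-r\eta^2/2)$. This is less than $1$ for large $r$.
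\end{proof}

We fix such an $r\geqslant20$ and such unitaries $g_a$, and put
\[
d=r^2,\qquad N=d^8,\qquad L=256N .
\]
We identify $\{1,\ldots,d\}$ with $\{1,\ldots,r\}^2$, and index the basis of $\C^N$ by the words $j=(j_1,\ldots,j_8)\in\{1,\ldots,d\}^8$. For a $d$-tuple $w$ in a unital $C^*$-algebra $B$, define a $d$-tuple $\alpha(w)$ in $M_N(B)=M_N\otimes B$ by
\[
\alpha(w)_{(a,b)}=(g_a\otimes1)\,W\,(g_b\otimes1),\qquad
W=\sum_j e_{jj}\otimes w_{j_1}w_{j_2}\cdots w_{j_8}.
\]
This construction commutes with unital morphisms and direct sums. If the $w_i$ are contractions, or unitaries, then so are the $\alpha(w)_i$. For $Y\in S_2(\C^N\otimes\HH)$, put
\[
Y^\flat=N^{-1/2}\sum_jY_{jj}\in S_2(\HH).
\]
The following is the zig-zag estimate of \cite{RVW} and \cite{BST} in the form we need.

\begin{lemma}\label{zigzag}
If $w\in\BB(\HH)^d$ consists of contractions, then
\[
\|\Phi_{\alpha(w)}(Y)\|_2\leqslant\|\Phi_w^8(Y^\flat)\|_2+\tfrac1{200}\|Y\|_2,\qquad Y\in S_2(\C^N\otimes\HH).
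\]
In particular, $\gamma(w)\leqslant c$ implies $\gamma(\alpha(w))\leqslant c$.
\end{lemma}

\begin{proof}
Let $\Omega(Y)=WYW^*$. On $S_2(\C^N)\otimes S_2(\HH)$ we have
\[
\Phi_{\alpha(w)}=(G\otimes\id)\,\Omega\,(G\otimes\id).
\]
Since $G$, $E$ and $\Omega$ are contractions, this operator is within $2/400$ of $(E\otimes\id)\,\Omega\,(E\otimes\id)$. The isometry $V(X)=N^{-1/2}\,1\otimes X$ satisfies $VV^*=E\otimes\id$, $V^*(Y)=Y^\flat$ and $V^*\Omega V=\Phi_w^8$. This proves the inequality.

If $\gamma(w)\leqslant c$, then $\|\Phi_w\|\leqslant c$ by Lemma \ref{gamma}(i). Lemma \ref{gamma}(ii) gives $\gamma(\alpha(w))^2\leqslant c^8+\frac1{200}\leqslant c^2$.
\end{proof}

To keep track of compact errors, we associate with each positive $h\in\BB(\HH)$ the seminorm
\[
|X|_h=\big(\|h^{1/2}X\|_2^2+\|Xh^{1/2}\|_2^2\big)^{1/2},\qquad X\in S_2(\HH).
\]

\begin{lemma}\label{semi}
Let $h,h_1,\ldots,h_n$ be positive operators.
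\begin{itemize}
\item[(i)] $\frac1n\sum_s|X|_{h_s}\leqslant|X|_{\frac1n\sum h_s}$. Equivalently, $\sum_s|X|_{h_s}\leqslant|X|_{n\sum h_s}$.
\item[(ii)] $|VXV^*|_h\leqslant|X|_{V^*hV}$ for every contraction $V$ between Hilbert spaces.
\item[(iii)] For $Y\in S_1(\C^N\otimes\HH)$,
\[
\|Y^\flat\|_2\leqslant\|Y\|_2,\qquad |Y^\flat|_h\leqslant|Y|_{1\otimes h},\qquad \|Y^\flat\|_1\leqslant N^{-1/2}\|Y\|_1 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The quantity $|X|_h^2=\Tr\big(h(XX^*+X^*X)\big)$ is linear in $h$, and the square root is concave.

(ii) We have $\|h^{1/2}VXV^*\|_2\leqslant\|h^{1/2}VX\|_2=\|(V^*hV)^{1/2}X\|_2$, and similarly on the right.

(iii) The map $Y\mapsto Y^\flat$ is the adjoint of an isometry, and it intertwines left and right multiplication by $1\otimes h^{1/2}$ with those by $h^{1/2}$. This gives the first two inequalities. The third holds because the partial trace is contractive on $S_1$.
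\end{proof}

Let $J$ be an ideal of a unital $C^*$-algebra $B$. For $v\in(B/J)^d$, let $\hg(v)$ be the infimum of $\gamma(w)$ over all liftings $w\in B^d$ of $v$. If $(e_\iota)$ is an approximate unit of $J$, then $(e_\iota\otimes1)$ is an approximate unit of $J\otimes\BB$. Hence, for any lifting $w$ of $v$,
\begin{equation}\label{hat}
\hg(v)=\lim_\iota\gamma\big((1-e_\iota)w\big)=\frac1d\,\bigg\|\sum_i w_i\otimes z_i+J\otimes\BB\bigg\| .
\end{equation}
We use the same notation for the ideal $M_N(J)$ of $M_N(B)$. The columns of an $N\times L$ matrix $s$ are denoted by $s_1,\ldots,s_L$. Thus $s_l^*\alpha(v)s_l$ stands for the $d$-tuple $(s_l^*\alpha(v)_is_l)_i$.

\begin{proposition}\label{key}
Let $J$ be an ideal with bounded trace in a unital $C^*$-algebra $B$. Let $v\in(B/J)^d$ be a tuple of contractions and $s\in M_{N,L}(B/J)$ a contraction. Suppose that
\[
\hg\big(v-s_l^*\alpha(v)s_l\big)\leqslant2c,\qquad l=1,\ldots,L .
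\]
Then $\hg(\alpha(v))\leqslant c$.
\end{proposition}

\begin{proof}
Lift $v$ to a tuple of contractions $U\in B^d$, and $s$ to a contraction $T\in M_{N,L}(B)$. The tuples $Z_l=T_l^*\alpha(U)T_l$ consist of contractions. By hypothesis we can write
\[
U-Z_l=R_l+K_l,\qquad\gamma(R_l)\leqslant0.21,\qquad K_l\in J^d .
\]
Since $J$ has bounded trace, there is $h_0\in J_+$ such that
\begin{equation}\label{h0}
\sum_{l,i}K_{l,i}^*K_{l,i}\leqslant h_0+10^{-4}\cdot 1,\qquad M:=\sup_\rho\Tr\rho(h_0)<\infty .
\end{equation}
Here we may let $\rho$ run over the irreducible representations of $B$, since each of them is either zero or irreducible on $J$.

We first construct an element $h\in J_+$ which will absorb all errors lying in $J$. Define positive linear maps on $J$ by
\[
\Psi(k)=\frac1d\sum_iU_i^*kU_i,\qquad
k^\sharp=8\sum_{n=0}^7\Psi^n(k),\qquad
\Lambda(k)=\frac2L\sum_lT_l^*(1\otimes k^\sharp)T_l .
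\]
For $k\geqslant0$ we have $\Tr\rho(\Psi(k))\leqslant\Tr\rho(k)$, so $\Tr\rho(k^\sharp)\leqslant64\Tr\rho(k)$. Since $\sum_lT_lT_l^*=TT^*\leqslant1$, it follows that
\[
\Tr\rho(\Lambda(k))\leqslant\frac{2N}L\Tr\rho(k^\sharp)\leqslant\frac12\Tr\rho(k).
\]
The norm of a positive operator is at most its trace, so $\|\Lambda^n(h_0)\|\leqslant2^{-n}M$. The series $h=4\sum_{n\geqslant0}\Lambda^n(h_0)$ therefore converges in $J_+$, and
\begin{equation}\label{fixed}
h=4h_0+\Lambda(h).
\end{equation}

Fix an irreducible representation of $B$ on $\HH$ and suppress it from the notation. For $\varepsilon\geqslant0$, consider the statement
\begin{equation}\label{ind}
\|\Phi_U(X)\|_2\leqslant\tfrac12\|X\|_2+\varepsilon\|X\|_1+|X|_h\qquad\text{for all }X\in S_1(\HH).
\end{equation}
It holds for $\varepsilon=1$, because $\|\Phi_U(X)\|_2\leqslant\|X\|_2\leqslant\|X\|_1$. We show that if it holds for $\varepsilon$, then it holds for $\varepsilon/2$.

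The map $\Phi_U$ is contractive on $S_1(\HH)$, and $|\Phi_U(X)|_k\leqslant|X|_{\Psi(k)}$ by Lemma \ref{semi}(i) and (ii). Applying \eqref{ind} eight times, we get
\begin{align*}
\|\Phi_U^8(X)\|_2&\leqslant2^{-8}\|X\|_2+2\varepsilon\|X\|_1+\sum_{n=0}^7|X|_{\Psi^n(h)}\\
&\leqslant2^{-8}\|X\|_2+2\varepsilon\|X\|_1+|X|_{h^\sharp}.
\end{align*}
Note that $2^{-8}+\frac1{200}\leqslant0.009$ and $2N^{-1/2}\leqslant\frac12$. Lemmas \ref{zigzag} and \ref{semi}(iii) therefore give
\begin{equation}\label{alpha}
\|\Phi_{\alpha(U)}(Y)\|_2\leqslant0.009\,\|Y\|_2+\frac\varepsilon2\|Y\|_1+|Y|_{1\otimes h^\sharp}
\end{equation}
for all $Y\in S_1(\C^N\otimes\HH)$. Since $\Phi_{Z_l}(X)=T_l^*\,\Phi_{\alpha(U)}(T_lXT_l^*)\,T_l$, Lemma \ref{semi}(ii) yields
\begin{equation}\label{Z}
\|\Phi_{Z_l}(X)\|_2\leqslant0.009\,\|X\|_2+\frac\varepsilon2\|X\|_1+|X|_{T_l^*(1\otimes h^\sharp)T_l}.
\end{equation}

Next we compare $\Phi_{Z_l}$ with $\Phi_U$. We have
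\[
\Phi_U(X)-\Phi_{Z_l}(X)=\frac1d\sum_i(R_{l,i}+K_{l,i})XU_i^*+\frac1d\sum_iZ_{l,i}X(R_{l,i}+K_{l,i})^* .
\]
By Lemma \ref{gamma}(i), the two sums involving $R_l$ contribute at most $0.42\,\|X\|_2$ together. By \eqref{h0},
\begin{align*}
\|K_{l,i}X\|_2+\|XK_{l,i}^*\|_2&\leqslant0.02\,\|X\|_2+\|h_0^{1/2}X\|_2+\|Xh_0^{1/2}\|_2\\
&\leqslant0.02\,\|X\|_2+|X|_{2h_0}.
\end{align*}
Hence $\|\Phi_U(X)-\Phi_{Z_l}(X)\|_2\leqslant0.44\,\|X\|_2+|X|_{2h_0}$. Add this to \eqref{Z} and average over $l$. Using Lemma \ref{semi}(i) twice, we obtain
\begin{align*}
\|\Phi_U(X)\|_2&\leqslant0.449\,\|X\|_2+\frac\varepsilon2\|X\|_1+|X|_{2h_0}+|X|_{\Lambda(h)/2}\\
&\leqslant\frac12\|X\|_2+\frac\varepsilon2\|X\|_1+|X|_{4h_0+\Lambda(h)} .
\end{align*}
By \eqref{fixed}, this is \eqref{ind} for $\varepsilon/2$.

It follows that \eqref{ind} and \eqref{alpha} hold for arbitrarily small $\varepsilon$, and hence for $\varepsilon=0$, in every irreducible representation of $B$. Since $h^\sharp\in J$, there is a positive contraction $f\in1+J$ with $2\|fh^\sharp f\|\leqslant10^{-6}$. Put $F=1\otimes f\in M_N(B)$. The tuple $w=F\alpha(U)F$ lifts $\alpha(v)$, and in every irreducible representation
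\[
\|\Phi_w(Y)\|_2\leqslant\|\Phi_{\alpha(U)}(FYF)\|_2\leqslant0.009\,\|Y\|_2+|Y|_{1\otimes fh^\sharp f}\leqslant c^2\|Y\|_2 .
\]
As $S_1$ is dense in $S_2$, Lemma \ref{gamma}(ii) shows that $\gamma\leqslant c$ for the image of $w$ in each of these representations. Their direct sum is faithful, so $\gamma(w)\leqslant c$.
\end{proof}

We come to the second part, the construction of $A$. Let $P$ be the universal unital $C^*$-algebra generated by elements $u_i$ and self-adjoint elements $p_i,q_i$ for $1\leqslant i\leqslant d$, and by the entries of an $N\times L$ matrix $t$, subject to
\begin{equation}\label{rel}
\begin{gathered}
\|u_i\|\leqslant1,\qquad\|t\|\leqslant1,\\
\begin{pmatrix}p_i&u_i\\ u_i^*&q_i\end{pmatrix}\geqslant0,\qquad\sum_ip_i\leqslant cd,\qquad\sum_iq_i\leqslant cd .
\end{gathered}
\end{equation}
These relations bound all the generators, so $P$ exists. By Lemmas \ref{gamma}(iii) and \ref{zigzag},
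\begin{equation}\label{low}
\gamma(u)\leqslant c,\qquad\gamma(\alpha(u))\leqslant c .
\end{equation}
The next lemma is in the spirit of the projectivity results of \cite{LS}.

\begin{lemma}\label{P}
$P$ embeds unitally into $C^*(\F_2)$, and $P\omax\BB=P\otimes\BB$.
\end{lemma}

\begin{proof}
Let $x_1,\ldots,x_n$ be the self-adjoint generators of $P$ consisting of the elements $p_i-c/2$ and $q_i-c/2$, together with the real and imaginary parts of the $u_i$ and of the entries of $t$. A condition $\|a\|\leqslant1$ is equivalent to $\left(\begin{smallmatrix}1&a\\ a^*&1\end{smallmatrix}\right)\geqslant0$. Taking a direct sum, we can thus write \eqref{rel} as one inequality
\[
\ell(x):=a_0\otimes1+\sum_ka_k\otimes x_k\geqslant0
\]
with self-adjoint scalar matrices $a_k$. The matrix $a_0$ is positive definite. After conjugating by $a_0^{-1/2}$, we may assume $a_0=1$.

Let $\pi:C^*(\F_\infty)\to P$ be a surjective morphism, and let $y_k$ be self-adjoint liftings of the $x_k$. Let $(e_\iota)$ be an approximate unit of $\ker\pi$ and put $f_\iota=(1-e_\iota)^{1/2}$. The negative part of $\ell(y)$ has its entries in $\ker\pi$. Hence there are numbers $\delta_\iota\geqslant0$ tending to $0$ such that
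\[
\ell(f_\iota yf_\iota)=1\otimes e_\iota+(1\otimes f_\iota)\,\ell(y)\,(1\otimes f_\iota)\geqslant-\delta_\iota .
\]
So $x_k\mapsto(1+\delta_\iota)^{-1}f_\iota y_kf_\iota$ defines a unital morphism $\rho_\iota:P\to C^*(\F_\infty)$, and $\pi\rho_\iota\to\id_P$ pointwise in norm.

On a separable algebra, the ucp maps admitting a ucp lifting form a point-norm closed set (\cite{Arv}, Theorem 6). Thus $\id_P$ has a ucp lifting $\psi$. Complete positivity gives $\ell(\psi(x))\geqslant0$, so $x_k\mapsto\psi(x_k)$ defines a unital morphism which is a right inverse of $\pi$. Therefore $P$ is a retract of $C^*(\F_\infty)$, which is contained in $C^*(\F_2)$. The equality of tensor norms in Theorem A passes to retracts.
\end{proof}

Let $C$ be the unital $C^*$-subalgebra of $P$ generated by the $u_i$ and the entries of $t$. Let $I$ be the ideal of $C$ generated by the entries of the tuples
\[
y_l=u-t_l^*\alpha(u)t_l,\qquad l=1,\ldots,L .
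\]
Let $\tI$ be the closed linear span of $IPI$, that is, the hereditary subalgebra of $P$ generated by $I$. We define
\[
A=C+\tI\subset P .
\]

\begin{lemma}\label{A}
$A$ is a unital $C^*$-subalgebra of $P$, and $\tI$ is an ideal of $A$. Every approximate unit of $I$ is an approximate unit of $\tI$. Moreover, $A/\tI=C/I$ and $\tI\omax\BB=\tI\otimes\BB$.
\end{lemma}

\begin{proof}
Since $C\tI$ and $\tI C$ lie in $\tI$, the algebra $\tI$ is an ideal of $C^*(C,\tI)$. The sum of a $C^*$-subalgebra and an ideal is closed, so $A=C^*(C,\tI)$.

An approximate unit $(e_\iota)$ of $I$ is clearly one of $\tI$. If $a\in C\cap\tI$, then $a=\lim e_\iota a\in I$. Hence $C\cap\tI=I$ and $A/\tI=C/I$.

Finally, the completely positive contractions $a\mapsto e_\iota ae_\iota$ map $P$ into $\tI$ and converge to the identity on $\tI$. For $x\in\tI\odot\BB$, this and Lemma \ref{P} give
\[
\|x\|_{\tI\omax\BB}\leqslant\|x\|_{P\omax\BB}=\|x\|_{\min}.\qedhere
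\]
\end{proof}

\begin{proposition}\label{lift}
Let $J$ be a separable ideal with bounded trace in a unital $C^*$-algebra $B$. Then every unital morphism $\tau:A\to B/J$ has a ucp lifting.
\end{proposition}

\begin{proof}
By Theorem B, it suffices to prove that $\sigma=\sigma_\tau$ is contractive for the minimal norm. By \eqref{hat},
\begin{equation}\label{sig}
\hg(\tau(w))=\frac1d\,\bigg\|\sigma\Big(\sum_iw_i\otimes z_i\Big)\bigg\|,\qquad w\in A^d .
\end{equation}

Represent $(B\otimes\BB)/(J\otimes\BB)$ faithfully on a Hilbert space. Write $\sigma=\sigma_1\oplus\sigma_2$, where $\sigma_1$ is nondegenerate on $\tI\odot\BB$ and $\sigma_2$ vanishes there. Let $(e_\iota)$ be an approximate unit of $I$. By Lemma \ref{A}, $\sigma$ is contractive for the minimal norm on $\tI\odot\BB$. For $x\in A\odot\BB$, the operator $\sigma_1(x)\oplus0$ is the strong limit of $\sigma((e_\iota\otimes1)x)$. Therefore
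\begin{equation}\label{s1}
\|\sigma_1(x)\|\leqslant\|x\|_{\min},\qquad x\in A\odot\BB .
\end{equation}

Put $v=\tau(u)$ and $s=\tau(t)$. We first show that $\hg(v)\leqslant c$. By \eqref{low} we have $\gamma(y_l)\leqslant2c$. The entries of $y_l$ lie in $\tI$, so \eqref{sig} gives
\[
\hg\big(v-s_l^*\alpha(v)s_l\big)=\hg(\tau(y_l))\leqslant\gamma(y_l)\leqslant2c .
\]
Proposition \ref{key} yields $\hg(\alpha(v))\leqslant c$. Since $s_1$ lifts to a contraction, also $\hg(s_1^*\alpha(v)s_1)\leqslant c$. As $\sigma_2$ annihilates $\sum_iy_{1,i}\otimes z_i$, we get from \eqref{sig}
\[
\bigg\|\sigma_2\Big(\sum_iu_i\otimes z_i\Big)\bigg\|
=\bigg\|\sigma_2\Big(\sum_it_1^*\alpha(u)_it_1\otimes z_i\Big)\bigg\|\leqslant cd .
\]
The same bound holds for $\sigma_1(\sum u_i\otimes z_i)$, by \eqref{low} and \eqref{s1}. Hence $\hg(v)\leqslant c$.

Next we treat the restriction of $\sigma$ to $C\odot\BB$. Let $0<\kappa<1$. By \eqref{hat}, the tuple $\kappa v$ has a lifting $U\in B^d$ which consists of contractions and satisfies $\gamma(U)\leqslant c$. Let $T$ be a contractive lifting of $s$, and represent $B$ faithfully on $\HH$. Lemma \ref{gamma}(iii) provides operators in $\BB(\HH)$ which, together with $U$ and $T$, satisfy \eqref{rel}. The resulting representation of $P$ maps $C$ into $B$.

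We thus obtain a unital morphism $\rho_\kappa:C\to B$ whose composition with the quotient map sends $u$ to $\kappa v$ and $t$ to $s$. As $\kappa\to1$, these compositions converge pointwise in norm to $\tau|_C$. Hence
\begin{equation}\label{sC}
\|\sigma(x)\|=\lim_{\kappa\to1}\big\|(\rho_\kappa\otimes\id)(x)+J\otimes\BB\big\|\leqslant\|x\|_{\min},\qquad x\in C\odot\BB .
\end{equation}

Finally, let $x\in A\odot\BB$. Write $x=x'+x''$ with $x'\in C\odot\BB$ and $x''\in\tI\odot\BB$, and put $f_\iota=(1-e_\iota)\otimes1$. Then $f_\iota x'\in C\odot\BB$ and $\sigma_2(x)=\sigma_2(f_\iota x')$. By \eqref{sC},
\[
\|\sigma_2(x)\|\leqslant\|f_\iota x'\|_{\min}\leqslant\|x\|_{\min}+\|f_\iota x''\|_{\min}.
\]
The last term tends to $0$ by Lemma \ref{A}. Together with \eqref{s1}, this gives $\|\sigma(x)\|\leqslant\|x\|_{\min}$.
\end{proof}

\begin{proposition}\label{fail}
There are unitaries $b_1,\ldots,b_d\in\BB$ such that
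\[
\bigg\|\sum_iu_i\otimes b_i\bigg\|_{A\omax\BB}=d,\qquad
\bigg\|\sum_iu_i\otimes b_i\bigg\|_{A\otimes\BB}\leqslant\frac d{10}.
\]
\end{proposition}

\begin{proof}
The second inequality holds for all unitaries $b_i$, by \eqref{low} and Lemma \ref{gamma}(i). For the first, we construct a representation of $C/I$ from an infinite backward orbit of $\alpha$.

Let $\lambda=(\lambda_1,\ldots,\lambda_d)$ be the canonical generators of the group von Neumann algebra $L(\F_d)$. Let $e_i$ and $f_i$ be the projections of $\ell^2(\F_d)$ onto the spans of the reduced words beginning with the $i$-th generator and with its inverse, respectively. Then $\lambda_i=e_i\lambda_i+\lambda_if_i$. Since the projections are mutually orthogonal,
\[
\gamma(\lambda)\leqslant2/\sqrt d\leqslant c .
\]
By Lemma \ref{zigzag}, each iterate $\alpha^k(\lambda)$ is a tuple of unitaries in $M_{N^k}(L(\F_d))$ with $\gamma\leqslant c$.

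Fix a free ultrafilter $\omega$ on $\N$. For $j\geqslant0$, form the tracial ultraproduct and the tuple
\[
\NN_j=\prod_{k\to\omega}M_{N^{k-j}}(L(\F_d)),\qquad v^{(j)}=\big(\alpha^{k-j}(\lambda)\big)_{k\geqslant j}\in\NN_j^{\,d}.
\]
The $v^{(j)}$ are tuples of unitaries, and
\[
\NN_j=M_N\otimes\NN_{j+1},\qquad v^{(j)}=\alpha(v^{(j+1)}),\qquad\gamma(v^{(j)})\leqslant c .
\]

The space $\HH_0=L^2(\NN_0)$ carries commuting left and right actions of $\NN_0$. The left action of $M_N$ gives a decomposition $\HH_0=\C^N\otimes\HH_1$. Both the left action of $\NN_1$ and the right action of $\NN_0$ commute with $M_N$, so they come from actions on $\HH_1$. Continuing in this way, we get $\NN_j$-$\NN_0$ bimodules $\HH_j$ with $\HH_j=\C^N\otimes\HH_{j+1}$. Put
\[
\HH=\bigoplus_{j\geqslant0}\HH_j\otimes\ell^2,\qquad U_i=\bigoplus_{j\geqslant0}v^{(j)}_i\otimes1 .
\]
The identifications $\HH_j=\C^N\otimes\HH_{j+1}$ define an isometry $S:\HH\to\C^N\otimes\HH$ with $\alpha(U)_iS=SU_i$. Choose isometries $V_1,\ldots,V_L$ on $\ell^2$ with orthogonal ranges, and let $T_l=S(1\otimes V_l)$. The matrix $T$ with columns $T_l$ is a contraction, and
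\[
T_l^*\alpha(U)T_l=U,\qquad l=1,\ldots,L .
\]

Since $\gamma(U)\leqslant c$, Lemma \ref{gamma}(iii) gives a representation of $P$ on $\HH$ sending $u$ to $U$ and $t$ to $T$. Its restriction to $C$ vanishes on $I$. This restriction commutes with the right action of $\NN_0$, because the $U_i$ and the entries of $T$ do. Composing with $A\to A/\tI=C/I$, we obtain a representation $\rho$ of $A$ which commutes with the right action and satisfies $\rho(u)=U$.

Write $v=v^{(0)}$. As $\F_d$ is residually finite, $\lambda$ is a limit in $\ast$-moments of tuples of unitary matrices. Each $\ast$-moment of $\alpha(w)$ is a fixed linear combination of $\ast$-moments of $w$. Hence every $\alpha^k(\lambda)$ is such a limit, and therefore so is $v$. Choose tuples of unitaries $a^{(n)}\in(M_{k_n})^d$ converging to $v$ in $\ast$-moments, and put
\[
a_i=\bigoplus_na_i^{(n)}\in\prod_nM_{k_n}\subset\BB .
\]
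The images of the $a_i$ in the tracial ultraproduct of the $M_{k_n}$ generate a copy of $W^*(v)$. Compose the block diagonal expectation $\BB\to\prod M_{k_n}$, the quotient map onto the ultraproduct, and the trace preserving conditional expectation onto this copy. We obtain a ucp map $\theta:\BB\to\NN_0$ with $\theta(a_i)=v_i$.

For $b\in\BB$, let $\theta'(b)$ be the right action on $\HH$ of $\theta(b^{\mathsf T})$, where $b^{\mathsf T}$ is the transpose. Transposition and the right action both reverse products, so $\theta'$ is ucp. Its range commutes with $\rho(A)$. Therefore $a\otimes b\mapsto\rho(a)\theta'(b)$ is contractive on $A\omax\BB$ (see \cite{Bo2}, Remark 2).

Take $b_i=(a_i^*)^{\mathsf T}$, and let $\xi\in\HH_0\otimes\ell^2$ be the tensor product of the trace vector and a unit vector. Then
\[
\rho(u_i)\theta'(b_i)\xi=v_i\,\xi\,v_i^*=\xi
\]
for every $i$. So the maximal norm of $\sum u_i\otimes b_i$ is at least $d$, and it is clearly at most $d$.
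\end{proof}

\begin{proof}[Proof of Theorem D]
By Lemmas \ref{P} and \ref{A}, we may regard $A$ as a unital $C^*$-subalgebra of $C^*(\F_2)$. It fails the LLP by Proposition \ref{fail} and Theorem A.

Part (ii) is Proposition \ref{lift} when $B$ and the morphism $\tau:A\to B/J$ are unital. In general, let $B^+$ be obtained by adjoining a unit to $B$, and let $\chi$ be the restriction to $A$ of the trivial representation of $\F_2$. The unital morphism
\[
A\to B^+/J,\qquad a\mapsto\tau(a)+\chi(a)(1-\tau(1)),
\]
has a ucp lifting $\psi$. If $b\in B$ is a positive contraction lifting $\tau(1)$, then $b\psi(\cdot)b$ is a completely positive contraction from $A$ to $B$ which lifts $\tau$.
\end{proof}

For the last part we need two permanence properties.

\begin{lemma}\label{perm}
The class of separable unital $C^*$-algebras for which $\Ext$ is a group is closed under
\begin{itemize}
\item[(i)] tensor products with separable unital nuclear $C^*$-algebras;
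\item[(ii)] inductive limits of sequences with unital injective connecting maps.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Theorem B to the ideal $\KK$ of $\BB$.

(i) Suppose that $\Ext(A_1)$ is a group and $A_2$ is nuclear. Let $\tau:A_1\otimes A_2\to\BB/\KK$ be a unital morphism. Since $\tau|_{A_1}$ lifts, the restriction of $\sigma_\tau$ to $A_1\odot\BB$ extends to $A_1\otimes\BB$. It commutes with the image of $A_2$. Hence $\sigma_\tau$ extends to
\[
(A_1\otimes\BB)\omax A_2=A_1\otimes A_2\otimes\BB .
\]

(ii) Let $\tau$ be a unital morphism from $\varinjlim A_n$ to $\BB/\KK$. Then $\sigma_\tau$ is contractive for the minimal norm on each $A_n\odot\BB$. Approximating a finite sum of elementary tensors term by term gives the same estimate on $(\varinjlim A_n)\odot\BB$.
\end{proof}

\begin{proof}[Proof of Theorem E]
We apply the inductive limit construction of Goodearl (\cite{Goo}) and Dadarlat (\cite{Dad}) to the algebra $A$ of Theorem D. Since $A$ is separable and residually finite dimensional, there are unital representations $\pi_n:A\to M_{m_n}$ such that every tail of the sequence $(\pi_n)$ separates the points of $A$. Put $k_1=1$, $k_{n+1}=k_n(1+m_n)$ and $A_n=M_{k_n}(A)$. Define unital embeddings
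\[
A_n\to A_{n+1},\qquad x\mapsto\operatorname{diag}\big(x,\,(\id\otimes\pi_n)(x)\big),
\]
where the second block is regarded as a matrix over $\C1\subset A$. Let $D$ be the inductive limit. By Lemma \ref{perm}, $\Ext(D)$ is a group. The algebra $D$ is quasidiagonal, being the closure of an increasing union of residually finite dimensional algebras.

If $0\neq x\in A_n$, then $(\id\otimes\pi_m)(x)\neq0$ for some $m\geqslant n$. The image of $x$ in $A_{m+1}$ then has a nonzero scalar entry, so it generates $A_{m+1}$ as an ideal. Every nonzero ideal of $D$ meets some $A_n$ nontrivially. Hence $D$ is simple.

The maps $A_n\to A$ taking a matrix to its $(1,1)$ entry are ucp and compatible with the embeddings. They define a ucp left inverse of the inclusion $A=A_1\subset D$. Composing with a slice map gives a ucp left inverse of $A\subset D\otimes\OO_2$. Both inclusions therefore preserve the maximal norm on $A\odot\BB$. By Proposition \ref{fail}, neither $D$ nor $D\otimes\OO_2$ has the LLP.

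The algebra $D\otimes\OO_2$ is simple and purely infinite (\cite{Ror}, Theorem 4.1.10). By Lemma \ref{perm}, $\Ext(D\otimes\OO_2)$ is a group, so it equals $KK^1(D\otimes\OO_2,\C)$ (\cite{Bla}, 17.6). This group vanishes because $\OO_2$, and hence $D\otimes\OO_2$, is $KK$-equivalent to $0$.
\end{proof}

\begin{remark}
{\rm (i) By Lemma \ref{perm}, $\Ext(C(\mathbb T)\otimes A)$ is a group, while by Theorem A, $\Ext(C_0(\R)\otimes A)$ is not. So the property that $\Ext$ is a group does not pass to ideals. Since $\Ext(A,C_0(\R))$ is a group, a suspension cannot be moved from one variable of the semigroup to the other.

(ii) If $A'$ is separable and unital and $\Ext(A')$ is a group, then the full unital free product $A\ast A'$ is another example. Indeed, given a unital morphism $A\ast A'\to\BB/\KK$, lift its two restrictions and take the free product of the liftings (\cite{Bo1}), as in Proposition 7 of \cite{Bo2}. The LLP fails because $A\subset A\ast A'$ has a ucp left inverse, again by \cite{Bo1}.

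(iii) Some restriction on $J$ in Theorem D is necessary. By Proposition 6 of \cite{Bo2}, a surjection $C^*(\F_\infty)\to A$ is not even locally split. Our argument does not decide whether the LLP follows if $\Ext(\,\cdot\,,C)$ is a group for every separable nuclear $C$.}
\end{remark}

\end{document}
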